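\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,array,tabularx}
\usepackage{enumitem}
\usepackage[authoryear,round]{natbib}
\usepackage[hidelinks]{hyperref}
\usepackage[capitalise,noabbrev]{cleveref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\proofidea}{\noindent\emph{Proof idea.}\ }

\title{The Dichotomy Problem for Riesz Products:\\ Aliasing, Pointwise Energy, and the Limits of Kakutani's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Riesz products are a standard source of singular measures on the circle, and their factors behave in many respects like independent random variables. A problem going back to the 1970s asks whether two Riesz products on the same lacunary frequencies must be either equivalent or mutually singular, as in Kakutani's theorem, and what decides between the two cases. We show that the dichotomy is false and determine what replaces it. For all frequencies with $\lambda_{n+1}\ge3\lambda_n$ and all coefficients in the closed unit disc, the two products are equivalent on the set where an explicit pointwise energy is finite, and mutually singular on its complement. Up to null sets, the complement can be any closed subset of the circle, even when $\lambda_{n+1}/\lambda_n\to\infty$. In particular, two Riesz products can be equivalent on one half of the circle and singular on the other. Absolute continuity can also hold in one direction only. The cause is aliasing on the grid formed by the zeros of a factor. When each frequency divides the next, the criterion reduces to a numerical series: Riesz's product $\prod(1+\cos4^nt)$ is equivalent to $\prod(1+(1-\epsilon_n)\cos4^nt)$ exactly when $\sum\epsilon_n^{5/4}<\infty$, whereas independence predicts the exponent $3/2$. The prediction from independence is correct whenever $\sum(\lambda_n/\lambda_{n+1})^3<\infty$, and no weaker growth condition suffices.
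\end{abstract}

\noindent\textbf{Keywords:} Riesz products; Kakutani's dichotomy; Lebesgue decomposition; lacunary series; aliasing; Hellinger distance.

\section{Introduction}\label{sec:intro}

Many singular measures in harmonic analysis are built by multiplying oscillating factors, one for each scale. Given positive integers with $\lambda_{n+1}\ge3\lambda_n$ and complex numbers with $\abs{a_n}\le1$, the Riesz product is the probability measure
\begin{equation}\label{eq:riesz}
\mu_a=\prod_{n\ge1}\big(1+\operatorname{Re}(a_ne^{i\lambda_nt})\big)\,dt
\end{equation}
on the circle, defined as the weak limit of the partial products. The first example, with $\lambda_n=4^n$ and $a_n=1$, is due to \citet{Riesz}. \citet{Zygmund} proved that $\mu_a$ is absolutely continuous if $\sum\abs{a_n}^2<\infty$ and singular otherwise.

The next problem is to compare two products $\mu_a$ and $\mu_b$ on the same frequencies. If the phases $\lambda_nt$ were independent, the theorem of \citet{Kakutani} would make the two measures either equivalent or mutually singular, and a series computed from $a$ and $b$ would say which. \citet{BrownMoran} and \citet{Peyriere75} confirmed this picture for coefficients that stay away from the unit circle. \citet{KilmerSaeki} confirmed it for all coefficients when each factor is rotated by an independent random phase. The remaining case is that of deterministic products whose factors vanish or nearly vanish, and it includes Riesz's own example.

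\paragraph{What is at stake.} Riesz products occur as spectral measures of dynamical systems, as examples in the theory of measure algebras, and as models in multifractal analysis. In spectral theory only the equivalence class of the measure matters. The comparison problem also tests how far the analogy between lacunary series and independent variables extends. The work of \citet{Ritter} and \citet{KilmerSaeki}, and the survey of \citet{Kahane}, leave three questions which to our knowledge have remained open.
\begin{enumerate}[label=(\roman*),leftmargin=2em,itemsep=1pt]
\item \emph{Dichotomy.} Are $\mu_a$ and $\mu_b$ always equivalent or mutually singular?
\item \emph{Criterion.} What condition is necessary and sufficient for absolute continuity, and for singularity?
\item \emph{Independence.} When does Kakutani's series give the right answer?
\end{enumerate}

\paragraph{Contributions.} We answer all three.
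\begin{enumerate}[leftmargin=2em,itemsep=2pt]
\item \textbf{The pointwise frontier} (\cref{thm:frontier}). We find the Lebesgue decomposition for every pair of products \eqref{eq:riesz} on the same frequencies. The measures are equivalent where the sum of the squared relative differences of their factors is finite, and singular where it is infinite.
\item \textbf{Failure of the dichotomy} (\cref{thm:alias}). For every closed set $F$ there are two Riesz products that are singular on $F$ and equivalent off $F$. There are also two with $\mu_a\ll\mu_b$ but not $\mu_b\ll\mu_a$.
\item \textbf{A series for divisible frequencies} (\cref{thm:divisible}, \cref{cor:geometric}). If $\lambda_n$ divides $\lambda_{n+1}$, a numerical series decides. The same coefficients can give equivalent measures on the frequencies $3^n$ and singular ones on $4^n$, so no criterion in terms of $a$ and $b$ alone exists.
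\item \textbf{The range of Kakutani's series} (\cref{thm:window}). The series from the independent model decides whenever $\sum(\lambda_n/\lambda_{n+1})^3<\infty$, and this growth condition is optimal.
\end{enumerate}

\paragraph{The mechanism in brief.} The approach comes from the analysis of spatial confounding by \citet{Huang}. That paper decides between equivalence and singularity by conditioning on a covariate and adding up the information at each scale. It also exploits aliasing: on a grid, high frequencies can be designed to reproduce a prescribed effect at low frequencies. A Riesz product contains grids of its own. The factors $1-\cos\Lambda t$ and $1-(1-\epsilon)\cos\Lambda t$ differ appreciably, in relative terms, only near the points $2\pi j/\Lambda$. At those points the frequencies $4\Lambda+1,\,16\Lambda+1,\dots$ are all aliases of the frequency $1$. Later factors at these frequencies therefore multiply the mass near the grid by a power of $1+\cos t$. The position $t$ then plays the part of the covariate, and the information summed over scales can diverge at some positions and converge at others.

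\paragraph{A guide to the paper.} \Cref{sec:literature} reviews earlier work and \cref{sec:framework} fixes notation. The theorems are stated in \cref{sec:frontier,sec:alias,sec:restore}, each with a sketch of its proof, and are summarized in \cref{tab:glance}. Full proofs are in \cref{app:proofs}.

\begin{table}[t]
\centering\small
\caption{The results at a glance. The energy $\cI$ and the terms $\kappa_n$ and $H_n$ are defined in \eqref{eq:energy}, \eqref{eq:kappa} and \eqref{eq:H}.}\label{tab:glance}
\begin{tabularx}{\textwidth}{>{\raggedright\arraybackslash}p{4.7cm}Xl}
\toprule
Frequencies & Verdict & Reference\\
\midrule
Any, with $\lambda_{n+1}\ge3\lambda_n$ & equivalent on $\{\cI<\infty\}$, singular on $\{\cI=\infty\}$ & \cref{thm:frontier}\\
Suitable, with $\lambda_{n+1}/\lambda_n\to\infty$ & no dichotomy & \cref{thm:alias}\\
$\lambda_n$ divides $\lambda_{n+1}$ & dichotomy, decided by $\sum H_n$ & \cref{thm:divisible}\\
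$\sum(\lambda_n/\lambda_{n+1})^3<\infty$ & dichotomy, decided by $\sum\kappa_n$ & \cref{thm:window}\\
\bottomrule
\end{tabularx}
\end{table}

\section{The literature: coefficients, random phases and ergodicity}\label{sec:literature}

\subsection{Conditions on the coefficients}

\citet{BrownMoran} and \citet{Peyriere75} proved that $\sum\abs{a_n-b_n}^2=\infty$ implies singularity, and that convergence of this series implies equivalence when $\sup\abs{a_n}<1$. Near the unit circle the known sufficient conditions for equivalence carry a weight, as in $\sum\abs{a_n-b_n}^2/(2-\abs{a_n+b_n})<\infty$; see \citet{Ritter} and the refinements of \citet{KilmerSaeki}. For $a_n=1$ and $b_n=1-\epsilon_n$, the two conditions just displayed give singularity if $\sum\epsilon_n^2=\infty$ and equivalence if $\sum\epsilon_n<\infty$.

\subsection{Random phases and ergodic methods}

Suppose that $a_n$ and $b_n$ are both multiplied by $e^{i\omega_n}$, where the $\omega_n$ are independent and uniform. Then the dichotomy holds almost surely and Kakutani's series decides it \citep{KilmerSaeki,Fan91}. In the example above, the condition for equivalence becomes $\sum\epsilon_n^{3/2}<\infty$.

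A second route is ergodicity, because two measures that are quasi-invariant and ergodic under one countable group are equivalent or singular. This applies to divisible frequencies, for which Riesz products are $G$-measures; see \citet{BrownDooley91,BrownDooley94}, who also study equivalence within that class. \citet{Parreau} relates the ergodicity of Riesz products to the growth of their frequencies.

\subsection{Where this paper stands}

For measures that are locally equivalent along a filtration, \citet{KLS} describe the Lebesgue decomposition through a random series of conditional Hellinger distances. \Cref{thm:frontier} is modelled on their theorem. It does not follow from it, because the ratios of partial Riesz products need not form a martingale. \citet{Peyriere90} and \citet{Fan93} obtained martingale-like convergence theorems for lacunary trigonometric series under a Riesz product. Here we need such behaviour for quotients of factors, which have no uniform smoothness.

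From \citet{Huang} we take the conditional, scale-by-scale view of singularity (Theorems~1 and~5 there) and the use of aliases to build counterexamples (Theorem~2 there). That paper does not consider Riesz products, and none of its theorems is used in our proofs. The singular half of \cref{thm:frontier} is a short Hellinger argument of a classical kind. To our knowledge the equivalent half, the counterexamples, the exponents of \cref{cor:geometric} and the sharp growth condition are new.

\section{Framework}\label{sec:framework}

\subsection{Products and their tails}

Let $\T=\mathbb R/2\pi\mathbb Z$, let $dt$ be Lebesgue measure normalized to mass one, and for $x\in\T$ let $\abs x$ be the distance to $0$. Throughout, the frequencies are positive integers with $\lambda_{n+1}\ge3\lambda_n$, and the coefficients lie in the closed unit disc. Write
\[
g^a_n(t)=1+\operatorname{Re}(a_ne^{i\lambda_nt}),\qquad P^a_N=\prod_{n\le N}g^a_n .
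\]
The \emph{tail} $\mu_a^{>N}$ is the Riesz product obtained by replacing $a_1,\dots,a_N$ by zero. Two measures are \emph{equivalent on} a Borel set, or \emph{singular on} it, if their restrictions to the set are mutually absolutely continuous, or mutually singular. Riesz products have no atoms and give positive mass to every open arc (\cref{lem:spread}).

\subsection{The pointwise energy and Kakutani's series}

For two coefficient sequences put
\[
d_n=\abs{a_n-b_n},\qquad u_n=g^b_n-g^a_n,\qquad G_n=g^a_n+g^b_n,\qquad \eta_n=u_n/G_n\in[-1,1].
\]
Where $G_n=0$ we also have $u_n=0$, and there we set $\eta_n=u_n^2/G_n=0$. The \emph{pointwise energy} is
\begin{equation}\label{eq:energy}
\cI(t)=\sum_{n\ge1}\eta_n(t)^2=\sum_{n\ge1}\left(\frac{\operatorname{Re}\big((b_n-a_n)e^{i\lambda_nt}\big)}{2+\operatorname{Re}\big((a_n+b_n)e^{i\lambda_nt}\big)}\right)^2,
\end{equation}
and $\cI_N$ denotes its $N$th partial sum. \emph{Kakutani's series} is $\sum\kappa_n$, where
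\begin{equation}\label{eq:kappa}
\kappa_n=\int\frac{u_n^2}{G_n}\,dt .
\end{equation}
The number $\kappa_n$ depends only on $(a_n,b_n)$ and is within a factor $2$ of $\int(\sqrt{g^a_n}-\sqrt{g^b_n})^2dt$. For independent phases, $\sum\kappa_n<\infty$ would therefore be the condition for equivalence.

\section{The pointwise frontier}\label{sec:frontier}

\begin{theorem}[Pointwise frontier]\label{thm:frontier}
Let $\mu_a$ and $\mu_b$ be Riesz products on the same frequencies.
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item \textbf{Singularity.} They are singular on $\{\cI=\infty\}$.
\item \textbf{Equivalence.} They are equivalent on $\{\cI<\infty\}$.
\item \textbf{The classical case.} If $\sum d_n^2=\infty$, then $\cI=\infty$ almost everywhere for both measures.
\end{enumerate}
Thus $\mu_a\ll\mu_b$ if and only if $\mu_a(\cI<\infty)=1$, and $\mu_a\perp\mu_b$ if and only if $\mu_a(\cI<\infty)=0$.
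\end{theorem}

\proofidea The geometric mean of two factors is at most their arithmetic mean times $e^{-\eta_n^2/2}$, and the arithmetic means form another Riesz product. This gives (i). For (ii), observe $t$ with an error of size $1/\lambda_m$ whose density is a trigonometric polynomial. Given the observation, the conditional mean of $\eta_m+K\eta_m^2$ is non-negative, for an absolute constant $K$, while the earlier $\eta_n$ are nearly determined. The errors add up to a multiple of $\sum d_n^2$. A submartingale calculation then keeps $P^b_N/P^a_N$ away from zero, in $\mu_a$-probability, wherever the energy is finite. Details are in \cref{app:frontier}.

Parts (i) and (iii) recover the singularity theorem of Brown, Moran and Peyri\`ere. Part (ii) uses a special feature of Riesz products, and its analogue fails for general product measures. There, an event that is very rare under the first measure can carry much of the discrepancy under the second. In a Riesz product each factor is at most $2$ while the frequency at least triples, and this prevents mass from collecting at the zeros of a factor.

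\section{The aliasing theorem}\label{sec:alias}

By \cref{thm:frontier}, the dichotomy amounts to a zero--one law for the event $\{\cI<\infty\}$. Although no finite set of terms in \eqref{eq:energy} affects this event, there is no such law.

\begin{theorem}[Failure of the dichotomy]\label{thm:alias}
In both statements the frequencies can be chosen with $\lambda_{n+1}/\lambda_n\to\infty$.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item \textbf{A prescribed frontier.} For every closed set $F\subseteq\T$ there are Riesz products $\mu_a$ and $\mu_b$, on the same frequencies, that are singular on $F$ and equivalent on $\T\setminus F$.
\item \textbf{One-sided absolute continuity.} There are Riesz products $\mu_a$ and $\mu_b$, on the same frequencies, and a compact set $F$ such that $\mu_a\ll\mu_b$, $\mu_a(F)=0$ and $\mu_b(F)\ge1/2$.
\end{enumerate}
In particular, if $F$ in (a) is a closed half-circle, the two products are not mutually singular and neither is absolutely continuous with respect to the other.
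\end{theorem}

\proofidea The products consist of widely separated blocks of the form
\[
(1-r\cos\Lambda t)\prod_{j=1}^k\big(1+\cos((q^j\Lambda+1)t-\vartheta)\big),
\]
with $r=1$ in $\mu_a$ and $r=1-q^{-2k}$ in $\mu_b$. Hold $t$ fixed and average over the fast phase $\Lambda t$. The expected energy of the block is then of order $q^{-3k}(1+\cos(t-\vartheta))^k$ for $t$ near $\vartheta$, and it is exponentially smaller farther away. Repeating the block deposits a unit of energy on a short arc and almost none elsewhere. Covering $F$ by shorter and shorter arcs gives (a). For (b), the arcs at each stage are chosen to retain the mass of $\mu_b$ and to lose that of $\mu_a$. Details are in \cref{app:alias}.

The $k$ high-frequency factors of a block are the same in both products and contribute nothing to $\cI$. They act only by changing how often the lowest factor is seen near its zeros. For product measures, common factors cannot affect equivalence.

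\section{Which frequencies restore the dichotomy}\label{sec:restore}

\subsection{Divisible frequencies}

If $\lambda_n$ divides all later frequencies, the later factors look the same near every minimum of the $n$th factor. Aliasing still changes the energy, but by the same amount at every position.

\begin{theorem}[Divisible frequencies]\label{thm:divisible}
Suppose that $\lambda_n$ divides $\lambda_{n+1}$ for all $n$, and put
\begin{equation}\label{eq:H}
H_n=\int\frac{u_n^2}{G_n}\,d\mu_a^{>n}.
\end{equation}
Then $\mu_a$ and $\mu_b$ are equivalent if $\sum H_n<\infty$ and mutually singular otherwise.
\end{theorem}

\begin{corollary}[Geometric frequencies]\label{cor:geometric}
Let $q\ge3$ be an integer and $0\le\epsilon_n\le1$. The products $\prod(1+\cos q^nt)$ and $\prod(1+(1-\epsilon_n)\cos q^nt)$ are equivalent if $\sum\epsilon_n^{p}<\infty$ and mutually singular otherwise, where
\[
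p=2\quad\text{for odd }q,\qquad p=\frac32-\frac{\log2}{2\log q}\quad\text{for even }q .
\]
\end{corollary}

\proofidea By periodicity, the conditional energy at scale $n$ does not depend on the coarse observation, and it is comparable to $H_n$. For odd $q$ the next factor vanishes at the zeros of $1+\cos q^nt$, which removes their influence. For even $q$ every later factor is maximal there. Details are in \cref{app:restore}.

In this example Kakutani's series converges exactly when $\sum\epsilon_n^{3/2}<\infty$. It is therefore neither sufficient for equivalence ($q=4$, $\epsilon_n=n^{-0.7}$) nor necessary ($q=3$, $\epsilon_n=n^{-0.6}$).

\subsection{Rapidly growing frequencies}

\begin{theorem}[The range of Kakutani's series]\label{thm:window}
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item If $\sum(\lambda_n/\lambda_{n+1})^3<\infty$, then $\mu_a$ and $\mu_b$ are equivalent if $\sum\kappa_n<\infty$ and mutually singular otherwise.
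\item Let $q_n\ge3$ and $\sum q_n^{-3}=\infty$. Then there are frequencies with $\lambda_{n+1}/\lambda_n\ge q_n$, and equivalent Riesz products on them, for which $\sum\kappa_n=\infty$.
\end{enumerate}
\end{theorem}

\proofidea Let $q=\lambda_{n+1}/\lambda_n$. The tail distributes the phase $\lambda_nt$ like Lebesgue measure down to the resolution $1/q$. Finer structure matters only on an arc of length about $1/q$ on which both factors are of order $q^{-2}$ or less, and this arc contributes at most a multiple of $q^{-3}$. Details are in \cref{app:restore}.

\section{Discussion}\label{sec:discussion}

The part of Kakutani's theorem that survives for Riesz products is the addition of information over scales. The part that fails is the zero--one law, because the information at one scale depends on the alignment of the finer scales, and that alignment can vary slowly around the circle.

\paragraph{Limitations.} The proof of \cref{thm:frontier}(ii) uses the circle and the gap condition $\lambda_{n+1}\ge3\lambda_n$. We do not claim it for general dissociate sets or other compact groups. The growth condition of \cref{thm:window} is optimal for Kakutani's series. We have not found the slowest growth that forces the dichotomy itself: \cref{thm:alias} shows only that $\lambda_{n+1}/\lambda_n\to\infty$ is not enough.

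\paragraph{The broader point.} Randomizing the phases destroys the alignment between the zeros of one factor and the values of the later ones. This is why the random model obeys Kakutani's theorem, and why it predicts the wrong exponent even for the frequencies $3^n$ and $4^n$.

\appendix
\section{Complete proofs}\label{app:proofs}

\subsection{Guide to the proofs}

\Cref{thm:frontier} rests on three estimates: a bound on concentration (\cref{lem:spread}), an inequality at a single scale (\cref{lem:scale}), and a decoupling of that scale from the coarser ones (\cref{lem:decouple}). The other theorems follow by computing the set $\{\cI<\infty\}$.

\emph{Conventions.} ``Polynomial'' means trigonometric polynomial. The letters $c$ and $C$ stand for positive constants whose values may vary. They are absolute unless a subscript indicates otherwise, and $\asymp$ denotes two-sided bounds with such constants. We put $\gamma=1-\log2/\log3>0$.

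\subsection{Classical results used without proof}

\begin{enumerate}[label=(C\arabic*),leftmargin=3em,itemsep=2pt]
\item \emph{Geometric means.} If $\mu=f\nu$ and $\mu'=f'\nu$, the measure $\sqrt{\mu\mu'}=\sqrt{ff'}\,\nu$ does not depend on $\nu$ and is at most $(\mu+\mu')/2$. It vanishes on a Borel set exactly when $\mu$ and $\mu'$ are singular on that set.
\item \emph{Weak convergence.} Finite Borel measures on $\T$ are regular. If $\nu_N\to\nu$ weakly, then $\limsup\nu_N(A)\le\nu(A)$ for compact $A$, and $\nu_N(A)\to\nu(A)$ whenever $\nu(\partial A)=0$.
\item \emph{Two-scale averaging.} For continuous $f$ on $\T^2$, $\int f(t,\Lambda t)\,dt\to\iint f(t,x)\,dx\,dt$ as the integer $\Lambda$ tends to infinity. (It suffices to check this on characters.)
\item \emph{The Abel--Dini theorem.} If $z_n>0$, $\sum z_n=\infty$ and $Z_n=1+\sum_{j\le n}z_j$, then $\sum z_n/Z_n^p$ diverges for $p=1$ and converges for $p>1$.
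\end{enumerate}

\subsection{Auxiliary lemmas}

\begin{lemma}[Finite resolution]\label{lem:resolution}
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item $P^a_N$ has mean one and degree less than $\lambda_{N+1}/2$, and $\mu_a=P^a_N\mu_a^{>N}$. If $W$ is a polynomial of degree less than $\lambda_{N+1}$, then $\int W\,d\mu_a^{>N}=\int W\,dt$.
\item The probability measures $P^b_N\mu_a^{>N}$ converge weakly to $\mu_b$.
\item Fix the first $N$ frequencies and coefficients. Let $f$ be continuous, or the indicator of a finite union of arcs. Then $\int f\,d\mu_a\to\int fP^a_N\,dt$ as $\lambda_{N+1}\to\infty$, uniformly in all later frequencies and coefficients.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The gap condition gives $\sum_{n\le N}\lambda_n<\lambda_{N+1}/2$. Hence a signed sum of distinct frequencies with largest term $\lambda_M$ has modulus greater than $\lambda_M/2$. If all its terms have index above $N$, it is $\pm\lambda_{N+1}$ or has modulus greater than $\lambda_{N+2}/2>\lambda_{N+1}$. Expanding the products and passing to weak limits gives the claims.

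(b) If $\deg W\le\lambda_{N+1}/2$, then by (a) the integrals of $W$ against $P^b_N\mu_a^{>N}$ and against $\mu_b$ both equal $\int WP^b_N\,dt$.

(c) For a polynomial $f$ the two integrals are equal once $\lambda_{N+1}\ge2\deg f$. Approximate continuous functions uniformly by polynomials, and indicators from above and below by continuous functions.
\end{proof}

\begin{lemma}[Elementary bounds]\label{lem:elementary}
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item Let $g(x)=1+\operatorname{Re}(ze^{ix})$ with $\abs z\le1$, and let $\theta$ be a minimum point of $g$. Then $\abs{x-\theta}^2/\pi^2\le g(x)\le g(\theta)+\abs{x-\theta}^2/2$, and $\sqrt{2g}$ is $1$-Lipschitz.
\item For an integer $M\ge1$, let $\Phi_M(x)=\abs{M^{-1}\sum_{0\le j<M}e^{ijx}}^2=(1-\cos Mx)/(M^2(1-\cos x))$. This polynomial has degree $M-1$ and mean $1/M$. It satisfies $\Phi_M(x)\le\min\{1,\pi^2/(M\abs x)^2\}$, and $\Phi_M(x)\ge1/2$ for $\abs x\le1/M$.
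\item If $0\le z_m\le1$ for all $m$, then $\sum_mz_m\exp(-\sum_{n<m}z_n)\le e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) With $y=x-\theta$ we have $g=1-\abs z+\abs z(1-\cos y)\ge(1-\cos y)/2$, which gives both bounds. Also $(g')^2=\abs z^2\sin^2y\le2g$.
(b) The upper bound follows from $\abs{\sin(x/2)}\ge\abs x/\pi$. For the lower bound, centre the sum: every term then has real part at least $\cos(1/2)$.
(c) With $Z_m=\sum_{n\le m}z_n$, the $m$th term is at most $e\int_{Z_{m-1}}^{Z_m}e^{-s}ds$.
\end{proof}

\begin{lemma}[Non-concentration]\label{lem:spread}
Let $m\ge1$ and $D\ge1$, and let $W\ge0$ be a polynomial of degree at most $D\lambda_m$. For all $\theta\in\T$ and $r>0$,
\begin{equation}\label{eq:spread}
\int_{\abs{\lambda_mt-\theta}\le r}W\,d\mu_a^{>m}\le C(Dr)^\gamma\int W\,d\mu_a^{>m}.
\end{equation}
In particular every Riesz product $\mu$ satisfies
\begin{equation}\label{eq:smallball}
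\mu\{t:\abs{\lambda_mt-\theta}\le r\}\le Cr^\gamma ,
\end{equation}
has no atoms, and gives positive mass to every open arc.
\end{lemma}
\begin{proof}
We may assume $Dr\le1$. Let $N\ge m$ be the least index with $\lambda_{N+1}\ge2D\lambda_m$, and let $N'\ge N$ be the least index with $\lambda_{N'+1}\ge4\lambda_m/r$. The frequencies with $N<n\le N'$ lie in $[2D\lambda_m,4\lambda_m/r)$, so
\[
2^{N'-N}\le4(Dr)^{\gamma-1}.
\]
Put $V=W\prod_{m<n\le N}g^a_n$. Its degree is at most $4D\lambda_m$, and it is also less than $D\lambda_m+\lambda_{N+1}/2\le\lambda_{N+1}$. By \cref{lem:resolution}(a), $\int W\,d\mu_a^{>m}=\int V\,dt$.

Let $M=\lfloor1/r\rfloor\ge1/(2r)$. The polynomial $\Phi_M(\lambda_mt-\theta)\,W\prod_{m<n\le N'}g^a_n$ has degree less than $2\lambda_m/r+\lambda_{N'+1}/2\le\lambda_{N'+1}$. Using \cref{lem:resolution}(a) again, and $g^a_n\le2$, we bound the left side of \eqref{eq:spread} by
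\[
2\int\Phi_M(\lambda_mt-\theta)\,W\,d\mu_a^{>m}\le2\cdot2^{N'-N}\int\Phi_M(\lambda_mt-\theta)\,V\,dt .
\]
Expand $\Phi_M$ in its Fourier series. Its coefficients have modulus at most $1/M$, those of $V$ have modulus at most $\int V\,dt$, and only indices $\abs j\le4D$ contribute. So the last integral is at most $(8D+1)M^{-1}\int V\,dt\le18Dr\int V\,dt$. This proves \eqref{eq:spread}.

Taking $W=P^a_m$ and $D=2$ gives \eqref{eq:smallball}, and hence the absence of atoms. The tails converge weakly to $dt$, so a given open arc has positive $\mu_a^{>N}$-mass for large $N$. Since this tail has no atoms and $P^a_N$ has finitely many zeros, the arc has positive $\mu_a$-mass.
\end{proof}

\begin{lemma}[One scale]\label{lem:scale}
There is an absolute constant $K\ge1$ such that, for every polynomial $W\ge0$ of degree less than $\lambda_m$,
\begin{equation}\label{eq:compare}
\int Wg^a_m\eta_m^2\,d\mu_a^{>m}\le\int W\frac{u_m^2}{G_m}\,d\mu_a^{>m}\le K\int Wg^a_m\eta_m^2\,d\mu_a^{>m}
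\end{equation}
and
\begin{equation}\label{eq:drift}
\int Wg^a_m\,(\eta_m+K\eta_m^2)\,d\mu_a^{>m}\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Drop the index $m$ from $g^a,u,G,\eta$. The first inequality holds because $g^a\le G$. For the second, let $\nu=Wu^2\mu_a^{>m}$ and $B=\{g^a\le\tau^2G\}$, where $\tau\le1/(6\pi)$ is to be chosen. The measure $\nu$ gives no mass to $\{G=0\}$, and $\int d\nu/G<\infty$ because $u^2/G\le2$. Off $B$ we have $g^a\eta^2\ge\tau^2u^2/G$. So \eqref{eq:compare} holds with $K=2/\tau^2$ once we show that
\begin{equation}\label{eq:half}
\int_B\frac{d\nu}G\le\frac12\int\frac{d\nu}G .
\end{equation}
Regard $g^a$ and $G$ as functions of the phase $\lambda_mt$. Let $\theta$ minimize $g^a$, put $x=\lambda_mt-\theta$, and let $\delta\le2$ be the value of $\sqrt G$ at $x=0$. \Cref{lem:elementary}(a), applied to $g^a$ and to $G/2$, gives $\sqrt{g^a}\ge\abs x/\pi$ and $\abs{\sqrt G-\delta}\le\abs x$. On $B$ we therefore have $\abs x/\pi\le\tau(\delta+\abs x)$, whence $\abs x\le2\pi\tau\delta$ and $\sqrt G\ge\delta/2$.

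If $\delta=0$, then $B$ is finite and \eqref{eq:half} is trivial. Otherwise let $M=\lceil1/\delta\rceil\le3/\delta$, so that $\Phi_M(x)\ge1/2$ on $B$. The polynomial $\Phi_M(x)Wu^2$ has degree at most $(M+2)\lambda_m\le7\lambda_m/\delta$. By \eqref{eq:spread},
\[
\int_B\frac{d\nu}G\le\frac8{\delta^2}\int_{\abs x\le2\pi\tau\delta}\Phi_M(x)\,d\nu\le\frac{C\tau^\gamma}{\delta^2}\int\Phi_M(x)\,d\nu .
\]
Moreover $\Phi_M(x)G\le\min\{1,\pi^2\delta^2/\abs x^2\}(\delta+\abs x)^2\le(1+\pi)^2\delta^2$. The right side is thus at most $C\tau^\gamma\int d\nu/G$, and a small absolute $\tau$ gives \eqref{eq:half}.

Finally, $g^a=G(1-\eta)/2$, so $g^a\eta=u/2-u^2/(2G)$. By \cref{lem:resolution}(a), $\int Wu\,d\mu_a^{>m}=\int Wu\,dt=0$, because $u$ has only the frequencies $\pm\lambda_m$. Hence \eqref{eq:drift} follows from \eqref{eq:compare}.
\end{proof}

Put $\rho=3^{-\gamma/6}$ and $\Delta_m=d_m\sum_{n<m}\rho^{m-n}d_n$. Since $2d_md_n\le d_m^2+d_n^2$,
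\begin{equation}\label{eq:errors}
\sum_m\Delta_m\le C\sum_nd_n^2 .
\end{equation}

\begin{lemma}[Decoupling]\label{lem:decouple}
Let $f=\Psi(\eta_1,\dots,\eta_{m-1})$, where $\Psi\ge0$ is $L$-Lipschitz in each coordinate on $[-1,1]^{m-1}$. Let $X$ be a bounded Borel function with $g^a_m\abs X\le Ld_m$. Suppose that $\int Wg^a_mX\,d\mu_a^{>m}\ge0$ for all polynomials $W\ge0$ of degree less than $\lambda_m$. Then
\[
\int fX\,d\mu_a\ge-CL^2\Delta_m .
\]
\end{lemma}
\begin{proof}
Let $\mu'=P^a_{m-1}\mu_a^{>m}$, the Riesz product with $a_m$ replaced by zero, so that $\mu_a=g^a_m\mu'$. Let $J=\Phi_M^2/\int\Phi_M^2$ with $M=\lceil\lambda_m/4\rceil$. This is a probability density of degree at most $\lambda_m/2$, and $\int\abs zJ(z)\,dz\le C/\lambda_m$ by \cref{lem:elementary}(b).

Draw $T$ from $\mu'$, and put $Y=T+Z$ with $Z$ independent of $T$ and of density $J$. Given $Y$, draw an independent copy $T'$ from the conditional law of $T$. Then $(T',Y)$ has the law of $(T,Y)$. In particular $T'$ has law $\mu'$ and $\E\abs{T-T'}\le2\E\abs Z\le C/\lambda_m$.

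The conditional law of $T$ given $Y=y$ is proportional to $W\mu_a^{>m}$, where $W=J(y-\cdot)P^a_{m-1}$ is non-negative and has degree less than $\lambda_m$. By hypothesis, $\E[(g^a_mX)(T)\mid Y]\ge0$. Conditional independence then gives $\E[f(T')(g^a_mX)(T)]\ge0$, and so
\begin{equation}\label{eq:swap}
\int fX\,d\mu_a=\E\big[f(T)(g^a_mX)(T)\big]\ge-L^2d_m\sum_{n<m}\E\abs{\eta_n(T)-\eta_n(T')} .
\end{equation}
Fix $n<m$ and $0<\epsilon\le1$, and let $\tilde\eta_n=u_n/\max(G_n,\epsilon)$. This function has Lipschitz constant at most $3d_n\lambda_n/\epsilon^2$. Write $\mu'=g^a_n\mu''$, where $\mu''$ is the Riesz product with both $a_n$ and $a_m$ replaced by zero. The function $g^a_n\abs{\eta_n-\tilde\eta_n}$ is at most $d_n$ and vanishes unless $g^a_n<\epsilon$. By \cref{lem:elementary}(a) and \eqref{eq:smallball},
\[
\int\abs{\eta_n-\tilde\eta_n}\,d\mu'\le d_n\,\mu''(g^a_n<\epsilon)\le Cd_n\epsilon^{\gamma/2}.
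\]
Therefore $\E\abs{\eta_n(T)-\eta_n(T')}\le Cd_n(\epsilon^{\gamma/2}+\epsilon^{-2}\lambda_n/\lambda_m)$. With $\epsilon=(\lambda_n/\lambda_m)^{1/3}$ this is at most $Cd_n\rho^{m-n}$. Substitute in \eqref{eq:swap}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:frontier}}\label{app:frontier}

\emph{Idea.} The geometric mean of the two measures integrates $e^{\cI/2}$, so it lives where the energy is finite. On that set we bound the ratio of the partial products from below in probability, and pass to the weak limit on a compact subset.

\emph{Step 1 (part (i)).} We have $\sqrt{g^a_ng^b_n}=\frac12G_n\sqrt{1-\eta_n^2}\le\frac12G_ne^{-\eta_n^2/2}$. By \cref{lem:resolution}(a) and (C1),
\[
\int e^{\cI_N/2}\,d\sqrt{\mu_a\mu_b}\le\int\prod_{n\le N}\frac{G_n}2\;d\,\frac{\mu_a^{>N}+\mu_b^{>N}}2=1 .
\]
The last equality holds because $\prod_{n\le N}(G_n/2)$ is the partial Riesz product with coefficients $(a+b)/2$. By monotone convergence $\sqrt{\mu_a\mu_b}$ vanishes on $\{\cI=\infty\}$, and (C1) gives (i).

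\emph{Step 2 (part (iii)).} Suppose that $\cI$ is bounded on a Borel set $A$ with $\mu_a(A)>0$. The function $u_n$ has the form $d_n\cos(\lambda_nt-\theta_n)$, so \eqref{eq:smallball} gives $\mu_a(\abs{u_n}<\epsilon d_n)\le C\epsilon^\gamma$. Choose $\epsilon>0$ so that this is at most $\mu_a(A)/2$. Since $G_n\le4$, we get $\int_A\eta_n^2\,d\mu_a\ge\epsilon^2d_n^2\mu_a(A)/32$ for every $n$. Summing shows that $\sum d_n^2<\infty$. The same argument applies to $\mu_b$.

\emph{Step 3 (a submartingale estimate).} Put $X_n=\eta_n+K\eta_n^2$ and $S_N=\sum_{n\le N}X_n$. Let $\psi(s)=\sqrt{1+s^2}-s$, so that $\psi(s)\ge\max(0,-s)$, $-2\le\psi'\le0$ and $0\le\psi''\le1$. Taylor's formula and $\cI_m\ge\cI_{m-1}$ give
\[
e^{-\cI_m}\psi(S_m)-e^{-\cI_{m-1}}\psi(S_{m-1})\le-f_mX_m+Ce^{-\cI_{m-1}}\eta_m^2,\qquad f_m=-e^{-\cI_{m-1}}\psi'(S_{m-1}).
\]
As a function of $\eta_1,\dots,\eta_{m-1}$, $f_m$ is non-negative with partial derivatives bounded by $5+2K$. Also $g^a_m\abs{X_m}\le(1+K)d_m$. By \eqref{eq:drift} and \cref{lem:decouple}, $\int f_mX_m\,d\mu_a\ge-C\Delta_m$. Summing over $m$, and using \eqref{eq:errors} and \cref{lem:elementary}(c), we obtain
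\begin{equation}\label{eq:sub}
\sup_N\int e^{-\cI_N}\psi(S_N)\,d\mu_a\le C\Big(1+\sum_nd_n^2\Big).
\end{equation}

\emph{Step 4 (part (ii)).} Let $A\subseteq\{\cI<\infty\}$ be a Borel set with $\mu_a(A)>0$. By symmetry it suffices to show that $\mu_b(A)>0$. By Step 2 the right side of \eqref{eq:sub} is finite. Remove from $A$ the zeros of all the factors $g^a_n$ and $g^b_n$, a countable and hence null set. At the remaining points $\abs{\eta_n}<1$ for all $n$, $\eta_n\to0$, and $g^b_n/g^a_n=(1+\eta_n)/(1-\eta_n)$. Hence
\[
R=\sum_n\big|\log(g^b_n/g^a_n)-2X_n\big|<\infty\quad\text{on }A .
\]
By regularity there are a compact set $A'\subseteq A$ with $\mu_a(A')>0$ and a number $H$ such that $\cI\le H$ and $R\le H$ on $A'$. By \eqref{eq:sub} and Markov's inequality, there is $s>0$ with $\mu_a(A'\cap\{S_N\ge-s\})\ge\mu_a(A')/2$ for every $N$. On this set $P^b_N/P^a_N\ge e^{-2s-H}$, so
\[
\big(P^b_N\mu_a^{>N}\big)(A')=\int_{A'}\frac{P^b_N}{P^a_N}\,d\mu_a\ge\tfrac12e^{-2s-H}\mu_a(A')\qquad\text{for all }N .
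\]
Since $A'$ is compact, \cref{lem:resolution}(b) and (C2) give $\mu_b(A')>0$. The final assertions of the theorem follow from (i) and (ii). \qed

\subsection{Proof of Theorem~\ref{thm:alias}}\label{app:alias}

\emph{Idea.} We compute the energy of one block conditionally on the slow variable. For widely separated blocks, $\cI$ diverges where the sum of these conditional energies does. It remains to arrange the blocks so that this sum diverges on the prescribed set.

\emph{Step 1 (blocks).} A \emph{block} is specified by integers $q\ge4$ and $k\ge1$, a centre $\vartheta\in\T$, and an integer base frequency $\Lambda\ge1$. Its frequencies are $\Lambda,q\Lambda+1,\dots,q^k\Lambda+1$, and their successive ratios are at least $q-1$. Put $\epsilon=q^{-2k}$ and
\[
g^a(x)=1-\cos x,\qquad g^b(x)=1-(1-\epsilon)\cos x,\qquad \Pi(t,x)=\prod_{j=1}^k\big(1+\cos(q^jx+t-\vartheta)\big).
\]
For $\ast\in\{a,b\}$, the block contributes the $k+1$ factors of $g^\ast(\Lambda t)\Pi(t,\Lambda t)$ to $\mu_\ast$. It contributes $\eta(\Lambda t)^2$ to $\cI(t)$, where
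\[
\eta(x)=\frac{\epsilon\cos x}{\epsilon+(2-\epsilon)(1-\cos x)}
\]
is continuous. For fixed $t$, $g^\ast(x)\Pi(t,x)$ is a finite Riesz product in $x$ and so has mean one. Define the \emph{conditional energy}
\[
h^\ast(t)=\int\eta(x)^2g^\ast(x)\,\Pi(t,x)\,dx .
\]
It is continuous, takes values in $[0,1]$, and does not depend on $\Lambda$.

\emph{Step 2 (the conditional energy).} Let $\alpha=1+\cos(t-\vartheta)$ and $\bar\alpha=\max(\alpha,1)$. We claim that
\begin{equation}\label{eq:block}
h^\ast(t)\ge c\,q^{-3k}\alpha^k\quad\text{if }\alpha\ge1,\qquad h^\ast(t)\le C_q\,q^{-3k}\bar\alpha^k\quad\text{for all }t .
\end{equation}
The $j$th factor of $\Pi$ differs from $\alpha$ by at most $q^j\abs x$. For the lower bound, integrate over $q^{-k}/4\le\abs x\le q^{-k}/2$. There $\eta^2\ge c$, $g^\ast\ge cq^{-2k}$ and $\Pi\ge\alpha^k\prod_{j\le k}(1-q^{j-k}/2)\ge c\alpha^k$.

For the upper bound, let $0\le i\le k$. On the arc $\abs x\le\pi q^{-i}$, the product of the first $i$ factors of $\Pi$ is at most $\bar\alpha^i\prod_{j\le i}(1+\pi q^{j-i})\le C\bar\alpha^i$. The product of the other factors has mean one and period $2\pi q^{-i}$. Therefore
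\[
\int_{\abs x\le\pi q^{-i}}\Pi(t,x)\,dx\le C\bar\alpha^iq^{-i}.
\]
Also $\eta^2g^\ast\le C\epsilon^2/(\epsilon+\abs x^2)$. This is at most $C_q\epsilon^2q^{2i}$ on $\pi q^{-i-1}<\abs x\le\pi q^{-i}$ for $i<k$, and on $\abs x\le\pi q^{-k}$ for $i=k$. Hence $h^\ast\le C_q\epsilon^2\sum_{i\le k}(q\bar\alpha)^i\le C_qq^{-3k}\bar\alpha^k$.

\emph{Step 3 (stages).} Let $F$ be closed and non-empty, and let $l\ge1$. We construct a finite non-empty list of block parameters $(q,k,\vartheta)$, called \emph{stage $l$ for $F$}, with $q=l+3$ and such that, for both values of $\ast$,
\begin{equation}\label{eq:stage}
\sum h^\ast(t)\ge1\quad\text{on }F,\qquad\sum h^\ast(t)\le2^{-l}\quad\text{if }\operatorname{dist}(t,F)\ge1/l .
\end{equation}
Let $w=1/(2l)$, and cover $F$ by arcs of radius $w$ centred at points $\vartheta_1,\dots,\vartheta_p$ of $F$. For each centre take $\lceil q^{3k}/(c(1+\cos w)^k)\rceil$ copies of the block with that centre, where $c\le1$ is the constant in \eqref{eq:block}. The first inequality in \eqref{eq:stage} follows from \eqref{eq:block}. If $\operatorname{dist}(t,F)\ge2w$, then $\bar\alpha\le1+\cos2w$ for every centre, and the sum is at most
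\[
C_q\,p\left(\frac{1+\cos2w}{1+\cos w}\right)^k .
\]
Choose $k$ so that this is at most $2^{-l}$.

\emph{Step 4 (separating the blocks).} Consider any sequence of block parameters, indexed by $i\ge1$, with conditional energies $h^\ast_i$. Let $Z_i(t)$ be the contribution of block $i$ to $\cI(t)$, and let $Q^\ast_i$ be the product of the factors of $\mu_\ast$ in blocks $1,\dots,i$. We choose the base frequencies $\Lambda_i$ one at a time.

Let $f$ be either of the continuous functions $\exp(-\sum_{j<i}Z_j)$ and $\exp(-\sum_{j<i}h^\ast_j)$; neither depends on $\Lambda_i$. By (C3) and the definition of $h^\ast_i$,
\[
\int f\,(Z_i-h^\ast_i)\,Q^\ast_i\,dt\longrightarrow0\qquad\text{as }\Lambda_i\to\infty .
\]
There are four such integrals, one for each choice of $f$ and $\ast$. We impose three conditions on $\Lambda_i$:
\begin{itemize}[itemsep=0pt]
\item it is at least $i+2$ times the preceding frequency;
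\item the four integrals of block $i$ have modulus at most $2^{-i-1}$;
\item the four integrals of block $i-1$ change by at most $2^{-i}$ when $Q^\ast_{i-1}dt$ is replaced by any Riesz product that continues it with next frequency $\Lambda_i$.
\end{itemize}
All three hold for every sufficiently large $\Lambda_i$, the last by \cref{lem:resolution}(c), and none refers to later blocks. Call a sequence chosen in this way \emph{separated}. Its Riesz products satisfy
\[
\Big|\int f\,(Z_i-h^\ast_i)\,d\mu_\ast\Big|\le2^{-i}.
\]
Sum over $i$ for each choice of $f$ and apply \cref{lem:elementary}(c):
\[
\int\sum_ih^\ast_i\exp\Big(-\sum_{j<i}Z_j\Big)d\mu_\ast\le e+1,\qquad\int\sum_iZ_i\exp\Big(-\sum_{j<i}h^\ast_j\Big)d\mu_\ast\le e+1 .
\]
By the first bound, $\sum h^\ast_i<\infty$ almost everywhere on $\{\sum Z_i<\infty\}$. The second gives the converse. Thus, for every separated sequence,
\begin{equation}\label{eq:sets}
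\{\cI=\infty\}=\Big\{\sum_ih^\ast_i=\infty\Big\}\qquad\text{up to a $\mu_\ast$-null set.}
\end{equation}

\emph{Step 5 (part (a)).} If $F$ is empty, take $a=b$. Otherwise concatenate stages $1,2,\dots$ for $F$, with separated base frequencies. The ratios of successive frequencies are at least $3$ and tend to infinity. By \eqref{eq:stage}, $\sum_ih^\ast_i$ diverges exactly on $F$. By \eqref{eq:sets}, $\{\cI=\infty\}$ differs from $F$ by a set that is null for both measures. \Cref{thm:frontier} gives (a). The statement about the half-circle follows because both measures charge every open arc.

\emph{Step 6 (part (b): the induction).} We build finite separated sequences $\sigma_1,\sigma_2,\dots$, each extending the last, and sets $F_1\supseteq F_2\supseteq\cdots$, each a finite union of closed arcs (points allowed). The finite products $Q^a,Q^b$ of $\sigma_l$ will satisfy
\begin{equation}\label{eq:induct}
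\int_{F_l}Q^a\,dt<\frac2l,\qquad\int_{F_l}Q^b\,dt>\frac12 .
\end{equation}
Start with the empty sequence $\sigma_1$ and $F_1=\T$. Given $\sigma_l$ and $F_l$, use \cref{lem:resolution}(c) to require the next base frequency to be so large that every continuation satisfies
\begin{equation}\label{eq:locked}
\mu_a(F_l)<2/l,\qquad\mu_b(F_l)>1/2 .
\end{equation}
Continue $\sigma_l$ provisionally by stages $l,l+1,\dots$ for $F_l$, keeping the sequence separated. As in Step 5, the resulting products $\tilde\mu_a$ and $\tilde\mu_b$ are singular on $F_l$. So there is a compact $A\subseteq F_l$ with $\tilde\mu_a(A)=0$ and $\tilde\mu_b(A)>1/2$. Let $F_{l+1}$ be the intersection of $F_l$ with a closed $r$-neighbourhood of $A$, where $r$ is so small that $\tilde\mu_a(F_{l+1})<2/(l+1)$.

The set $F_{l+1}$ is a finite union of closed arcs, and its boundary is null for both measures. By (C2), we can truncate the provisional sequence after finitely many stages, at least one, so that \eqref{eq:induct} holds with $l+1$ in place of $l$. This truncation is $\sigma_{l+1}$. By \eqref{eq:stage}, the blocks added to $\sigma_l$ have total conditional energy at most $2^{1-l}$ at points with $\operatorname{dist}(t,F_l)\ge1/l$.

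\emph{Step 7 (part (b): conclusion).} Let $\mu_a,\mu_b$ be the products of the infinite sequence that extends all the $\sigma_l$. It is separated, and its frequency ratios tend to infinity. Put $F=\bigcap_lF_l$. By \eqref{eq:locked}, $\mu_a(F)=0$ and $\mu_b(F)\ge1/2$. If $t\notin F$, then $\operatorname{dist}(t,F_l)\ge1/l$ for all large $l$, so $\sum_ih^a_i(t)<\infty$. By \eqref{eq:sets}, $\cI<\infty$ holds $\mu_a$-almost everywhere, and \cref{thm:frontier} gives $\mu_a\ll\mu_b$. \qed

\subsection{Proof of Theorem~\ref{thm:divisible}, Corollary~\ref{cor:geometric} and Theorem~\ref{thm:window}}\label{app:restore}

\emph{Idea.} A zero--one law holds as soon as the energy at each scale is essentially unaffected by weights of lower frequency. We verify this property first by periodicity and then by a count of degrees.

\emph{Step 1 (a zero--one law).} Suppose there are numbers $v_m\ge0$ and a summable sequence $r_m\ge0$ such that
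\begin{equation}\label{eq:uniform}
cv_m-r_m\le\int W\frac{u_m^2}{G_m}\,d\mu_a^{>m}\le Cv_m+r_m
\end{equation}
for all $m$ and all polynomials $W\ge0$ of mean one and degree less than $\lambda_m$. We show that $\mu_a(\cI<\infty)$ equals $1$ if $\sum v_m<\infty$ and $0$ otherwise.

With $W=P^a_{m-1}$, \eqref{eq:compare} and \eqref{eq:uniform} give $\int\eta_m^2\,d\mu_a\le Cv_m+r_m$. This settles the first case. Conversely, suppose that $\mu_a(\cI<\infty)>0$, so that $\sum d_n^2<\infty$ by \cref{thm:frontier}(iii). Put $p_m=\max(cv_m-r_m,0)/K$. Taking $W=1$ shows that $p_m\le d_m$. For $W$ as above, $\int Wg^a_m\,d\mu_a^{>m}=1$ by \cref{lem:resolution}(a). So, by \eqref{eq:compare} and \eqref{eq:uniform}, \cref{lem:decouple} applies to $X=\eta_m^2-p_m$ and $f=e^{-\cI_{m-1}}$ with $L=3$. It gives
\[
p_m\int e^{-\cI}\,d\mu_a\le\int e^{-\cI_{m-1}}\eta_m^2\,d\mu_a+C\Delta_m .
\]
The right side is summable, by \cref{lem:elementary}(c) and \eqref{eq:errors}. Hence $\sum p_m<\infty$ and $\sum v_m<\infty$.

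\emph{Step 2 (\cref{thm:divisible}).} The measure $(u_m^2/G_m)\mu_a^{>m}$ is invariant under rotation by $2\pi/\lambda_m$, so its Fourier coefficients vanish for $0<\abs j<\lambda_m$. The integral in \eqref{eq:uniform} therefore equals $H_m$ for every admissible $W$. If $\sum H_m=\infty$, Step 1 gives $\mu_a(\cI<\infty)=0$, and the measures are singular. If $\sum H_m<\infty$, then $\mu_a(\cI<\infty)=1$, and so $\mu_b(\cI<\infty)>0$ by \cref{thm:frontier}(ii). The same zero--one law with $a$ and $b$ exchanged gives $\mu_b(\cI<\infty)=1$, and the measures are equivalent.

\emph{Step 3 (odd ratios).} Let the frequencies be divisible, $a_n=1$ and $b_n=1-\epsilon_n$ with $0\le\epsilon_n\le1$. In terms of $y=\lambda_nt-\pi$,
\begin{equation}\label{eq:profile}
\frac{u_n^2}{G_n}=\frac{\epsilon_n^2\cos^2y}{\epsilon_n+(2-\epsilon_n)(1-\cos y)}\asymp\frac{\epsilon_n^2\cos^2y}{\epsilon_n+\abs y^2},\qquad\text{so}\qquad\kappa_n\asymp\epsilon_n^{3/2}.
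\end{equation}
If $k=\lambda_{n+1}/\lambda_n$ is odd, then $g^a_{n+1}=1-\cos ky$, and $(u_n^2/G_n)g^a_{n+1}\le\epsilon_n^2k^2\Phi_k(y)$. Integrating against $\mu_a^{>n+1}$ by \cref{lem:resolution}(a) gives
\begin{equation}\label{eq:odd}
H_n\le k\,\epsilon_n^2 .
\end{equation}
With \cref{thm:divisible} and \cref{thm:frontier}, this proves \cref{cor:geometric} for odd $q$.

\emph{Step 4 (even $q$).} Let $\lambda_n=q^n$ with $q\ge4$ even. In this step constants may depend on $q$. The image of $\mu_a^{>n}$ under $t\mapsto y$ is $\varpi=\prod_{j\ge1}(1+\cos q^jy)\,dy$. On the arc $\abs y\le q^{-i}$, the product of the first $i$ factors lies between $c2^i$ and $2^i$. The remaining factors form a probability measure of period $2\pi q^{-i-1}$. Since $q>\pi$, the arc contains a full period, and this measure gives it mass comparable to $q^{-i}$. Hence
\[
\varpi(\abs y\le r)\asymp r^s\quad(0<r\le\pi),\qquad s=1-\frac{\log2}{\log q}.
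\]
Integrate \eqref{eq:profile} over $\abs y\le\sqrt{\epsilon_n}$ and over the dyadic shells outside this arc. Because $s<2$, the result is $H_n\asymp\epsilon_n^{1+s/2}$. This completes the proof of \cref{cor:geometric}.

\emph{Step 5 (\cref{thm:window}(a)).} Put $q=\lambda_{m+1}/\lambda_m$. We verify \eqref{eq:uniform} with $v_m=\kappa_m$ and $r_m=Cq^{-3}$. Since $u_m^2/G_m\le2$, we may assume $q\ge8$. Regard $u=u_m$ and $G=G_m$ as functions of $x=\lambda_mt-\theta$, with $\theta$ chosen so that $G$ is smallest at $x=0$. By \cref{lem:elementary}(a), $G\asymp\delta^2+\abs x^2$, where $\delta^2=\min G\le2$.

Let $\omega$ be the image of $W\mu_a^{>m}$ under $t\mapsto x$. By \cref{lem:resolution}(a), $\omega$ is a probability measure whose Fourier coefficients vanish for $0<\abs j\le q-1$. Put $s=\max(\delta,8/q)\le2$ and
\[
R(x)=\sum_MM^2\Phi_M(x)^2,
\]
the sum running over the powers of two with $1\le M\le2/s$. By \cref{lem:elementary}(b), $R\asymp1/(s^2+\abs x^2)$. Indeed, the upper bound follows by summing $\min\{M^2,\pi^4M^{-2}\abs x^{-4}\}$. For the lower bound keep one term: the largest $M\le1/\max(s,\abs x)$, or $M=1$ if there is none.

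The polynomial $u^2R$ has degree at most $q/2+2\le q-1$, so $\int u^2R\,d\omega$ equals $B:=\int u^2R\,dx$. We have $1/G\ge cR$ everywhere. We also have $1/G\le CR$, unless $\delta<8/q$ and $\abs x<8/q$. In that exceptional case $u^2/G\le G\le Cq^{-2}$, and with $M=\lfloor q/8\rfloor$,
\[
\omega(\abs x<8/q)\le2\int\Phi_M\,d\omega=2/M\le C/q .
\]
Consequently
\[
cB\le\int\frac{u^2}G\,d\omega\le C(B+q^{-3}).
\]
The same argument with $dx$ in place of $\omega$ gives the same bounds for $\kappa_m$, and \eqref{eq:uniform} follows. Since $\kappa_m$ is symmetric in $a$ and $b$, Step 1 applies to both measures, and \cref{thm:frontier} gives (a).

\emph{Step 6 (\cref{thm:window}(b)).} Choose odd integers $k_n\in[q_n,q_n+2)$, so that $\sum k_n^{-3}=\infty$, and let $\lambda_1=1$ and $\lambda_{n+1}=k_n\lambda_n$. Put
\[
Z_n=1+\sum_{j\le n}k_j^{-3},\qquad\epsilon_n=k_n^{-2}Z_n^{-2/3},\qquad a_n=1,\qquad b_n=1-\epsilon_n .
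\]
By \eqref{eq:profile} and \eqref{eq:odd}, $\kappa_n\asymp k_n^{-3}/Z_n$ and $H_n\le k_n^{-3}/Z_n^{4/3}$. By (C4), $\sum\kappa_n=\infty$ and $\sum H_n<\infty$. \Cref{thm:divisible} shows that the two products are equivalent. \qed

\end{document}
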